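\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\def\E{{\mathbb{E}}}
\def\HH{{\mathbb{H}}}
\def\fm{{\mathfrak{m}}}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\dee}{\mathrm{d}}
\newcommand\vol{\operatorname{vol}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Prob{\operatorname{Prob}}
\newcommand\Emp{\operatorname{Emp}}

\begin{document}
\title{Phase transitions for hard spheres in hyperbolic space of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the hard sphere model has a phase transition in hyperbolic space of every dimension. For $d\ge3$ and all large radii, entropy on sofic approximations to the isometry group yields two invariant Gibbs measures of different densities, at every activity above an exponentially small bound. We also show that uniqueness first fails at activity $(e+o(1))/\vol(B_{2r})$ as $r\sqrt d\to\infty$.
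\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a Euclidean or hyperbolic space, and fix a radius $r>0$ and an activity $\lambda>0$. A {\bf packing} is a subset of $X$ whose points are pairwise at distance at least $2r$. The hard sphere model on a bounded set $A$ is the Poisson process of intensity $\lambda$ on $A$, conditioned to be a packing. A {\bf Gibbs measure} is the law of a random packing of all of $X$ with the following property: given the points outside a bounded set $A$, the points inside form a Poisson process of intensity $\lambda$, conditioned on the union being a packing. For small $\lambda$ there is exactly one Gibbs measure. The model has a {\bf phase transition} if for some $\lambda$ there are several.

Simulations going back to Alder and Wainwright \cite{AW57} indicate a phase transition in $\R^3$, but no proof is known in any Euclidean space. Michelen and Perkins proved uniqueness for $\lambda<e/V$, where $V$ is the volume of a ball of radius $2r$ \cite{MP21}. Recently Bowen, Michelen and Perkins proved that a phase transition occurs in the hyperbolic plane \cite{BMP26}. They separate limits of Bernoulli factors from more rigid actions by means of the annealed sofic entropy of a free group. The isometry group of $\HH^d$ has free lattices only when $d=2$, and to our knowledge no phase transition has been established for any $d\ge3$ and any radius. This paper establishes one in every dimension.

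\subsection{Main results}

From now on $X=\HH^d$ has curvature $-1$ and $G$ is its group of orientation-preserving isometries. The {\bf intensity} $\rho(\mu)$ of a $G$-invariant random packing with law $\mu$ is its expected number of points per unit volume.

\begin{thm}\label{thm:coexist}
For every $d\ge3$ there are constants $r_0,C$ such that for all $r\ge r_0$ and $\lambda>0$ there exist $G$-invariant Gibbs measures $\mu_-,\mu_+$ with
$$\rho(\mu_-)\le Cr e^{-2(d-1)r},\qquad \rho(\mu_+)\ge \frac{\min(\lambda,1)}{Cr}\,e^{-dr}.$$
In particular, there are two invariant Gibbs measures of different intensities for every $\lambda>C^2r^2e^{-(d-2)r}$.
\end{thm}

Non-invariant Gibbs measures appear earlier. Our second theorem locates the point where uniqueness is first lost.

\begin{thm}\label{thm:threshold}
For every $c>e$ there is a constant $L$ with the following property. If $d\ge2$ and $r\sqrt d\ge L$ then at activity $\lambda=c/V$ there is a Gibbs measure which is not $G$-invariant. Consequently, if $\lambda_u(d,r)$ is the infimum of the activities with more than one Gibbs measure, then
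$$\lambda_u(d,r)\,V\to e\qquad\text{as } r\sqrt d\to\infty.$$
\end{thm}

So the bound of \cite{MP21} is asymptotically sharp, already in the plane. Moreover, every fixed radius $r>0$ has a phase transition in all sufficiently high dimensions. Radii below a constant multiple of $d^{-1/2}$ are not covered by either theorem.

\subsection{Sofic approximations}

Free energy per unit volume cannot usefully be defined by exhausting $\HH^d$ with balls, since most of a ball lies near its boundary. Bowen's entropy theory for locally compact groups \cite{Bow23} provides a substitute. One replaces large subsets of $G$ by finite volume spaces which look like $G$ near most points \cite{BB22}, such as its quotients by a chain of lattices. An action of $G$ is modelled by equivariant maps, called microstates, from these spaces into the action space. Their entropy is divided by the volume of the model, and they are compared with invariant measures through their empirical measures.

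We apply this scheme to the action of $G$ on the compact space of packings. A packing of a quotient manifold is a microstate. The one change is that sets of microstates are measured by Lebesgue volume, as in statistical mechanics, and not by separated subsets. Both measures in Theorem \ref{thm:coexist} come from the resulting free energy. The measure $\mu_+$ comes from its global optimum, while $\mu_-$ comes from improving it by local moves, starting from the empty packing.

\subsection{About the proofs}

The local moves make $\mu_-$ a limit of Bernoulli factors. It is Gibbs by Holley's free energy argument \cite{Hol71}, which Shriver adapted to sofic approximations of countable groups \cite{Shr23}. The plan of contrasting limits of Bernoulli factors with periodic packings is taken from \cite{BMP26}.

The main new step is Theorem \ref{thm:factor}, which says that a Bernoulli factor has intensity $O(V^{-1}\log V)$. This is the analogue of Bollob\'as's bound for independent sets in regular graphs \cite{Bol81}, but the proof uses neither free groups nor random graphs. Following Cs\'oka, Harangi and Vir\'ag \cite{CHV20}, we divide mutual information among the independent random inputs. We apply this to two opposite caps of a sphere, and charge each input to whichever cap points away from a fixed point at infinity. On the other side, a congruence condition in the style of Buser and Sarnak \cite{BS94} gives periodic packings with intensity of order $e^{-dr}$. This is far above $V^{-1}\log V$ when $d\ge3$.

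Theorem \ref{thm:threshold} has a direct proof. At activities of order $1/V$, the density nearly satisfies the mean field equation of Kirkwood and Monroe \cite{KM41}. For radial functions this becomes a delay equation, and we show that it sustains square waves even when errors are allowed at every step. Such waves are familiar for exact delay equations \cite{MN86}. Here they play the role of the even and odd states of the hard-core model on a tree \cite{Kel85}.

\subsection{Organization}

\begin{itemize}
\item \S\ref{S:prelim} gives a criterion for a limit measure to be Gibbs;
\item \S\ref{S:model} constructs two Gibbs measures from sofic approximations;
\item \S\ref{S:ineq} bounds the intensity of Bernoulli factors;
\item \S\ref{S:coexist} proves Theorem \ref{thm:coexist};
\item \S\ref{S:threshold} proves Theorem \ref{thm:threshold};
\item \S\ref{S:oq} collects questions, and \S\ref{S:ni} collects notation.
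\end{itemize}

\section{Preliminaries on packings and Gibbs measures}\label{S:prelim}

Fix $o\in X$. Let $B(x,s)$ be the open ball of radius $s$ about $x$, and put $b=\vol B(o,1)$ and $n=d-1$. Let $\Omega$ be the set of packings. We regard packings as counting measures and use the vague topology, so $\Omega$ is a compact metrizable $G$-space. The intensity is a continuous affine function on the space $\Prob_G(\Omega)$ of invariant probability measures. A function on $\Omega$ is {\bf local} if it depends only on the points in some bounded set. Continuous local functions are dense in $C(\Omega)$.

For a set $A$ of finite volume, let $\fm_A$ be the measure on finite subsets of $A$ whose restriction to $k$-point sets is the image of $\vol^k/k!$. Thus $\int s^{|\omega|}\,\dee\fm_A(\omega)=e^{s\vol(A)}$.

\begin{defn}
For a bounded Borel set $A\subset X$, let $P_A(\omega,\cdot)$ be the law of $(\omega\setminus A)\cup\omega'$, where $\omega'$ has density proportional to
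$$\lambda^{|\omega'|}\,1\{(\omega\setminus A)\cup\omega'\in\Omega\}$$
with respect to $\fm_A$. A measure $\mu\in\Prob(\Omega)$ is {\bf Gibbs} if $\mu P_A=\mu$ for all such $A$.
\end{defn}

By the Georgii--Nguyen--Zessin theorem \cite{NZ79}, $\mu$ is Gibbs if and only if
\begin{equation}\label{E:gnz}
\int\sum_{x\in\omega}f(x,\omega\setminus\{x\})\,\dee\mu(\omega)
=\lambda\iint f(x,\omega)\,1\{\dist(x,\omega)\ge2r\}\,\dee x\,\dee\mu(\omega)
\end{equation}
for all measurable $f\ge0$.

\begin{lem}\label{L:limit}
Suppose $\mu_j\to\mu$ in $\Prob(\Omega)$, and that for every unit ball $B$,
\begin{enumerate}
\item $\mu$-almost every packing is disjoint from $\partial B$;
\item $\mu_j(f-P_Bf)\to0$ for every continuous local $f$.
\end{enumerate}
Then $\mu$ is Gibbs. If the $\mu_j$ are invariant, then (1) is automatic and it suffices to check (2) for $B=B(o,1)$.
\end{lem}

\begin{proof}
By dominated convergence, $P_Bf$ is continuous at every packing disjoint from $\partial B$. So $\mu P_B=\mu$. The identity
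$$\int\sum_{x\in\omega'}h(x,\omega'\setminus\{x\})\,\dee\fm_B(\omega')=\iint_B h(x,\omega')\,\dee x\,\dee\fm_B(\omega')$$
now gives (\ref{E:gnz}) for every $f$ supported in $B\times\Omega$. Any $f\ge0$ is a countable sum of such functions. For the last statement, note that an invariant random packing almost surely misses a given set of volume zero.
\end{proof}

\section{Entropy on model spaces}\label{S:model}

In this section $r\ge1$. Fix a torsion-free cocompact lattice $\Lambda<G$, which exists by \cite{Bor63}.

\begin{defn}
A measure $\mu\in\Prob_G(\Omega)$ is a {\bf Bernoulli factor} if it is the law of a $\Lambda$-equivariant measurable function of an i.i.d.\ family $(Z_g)_{g\in\Lambda}$.
\end{defn}

We prove the following two propositions.

\begin{prop}\label{P:dense}
Let $S\subset X$ be a finite union of orbits of a lattice, with $\tau$ points per unit volume. Suppose distinct points of $S$ are at distance at least $2r+2$. Then there is an invariant Gibbs measure whose intensity $\rho$ satisfies
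$$\rho\log(e\lambda/\rho)\ge\tau\log(1+\lambda b).$$
\end{prop}

\begin{prop}\label{P:dilute}
For every $\lambda>0$, the closed convex hull of the Bernoulli factors contains a Gibbs measure.
\end{prop}

\subsection{Microstates}

A lattice $\G<G$ is finitely generated and linear. So it has a decreasing chain of torsion-free normal finite-index subgroups $\G_i$ with trivial intersection. Let $M_i=\G_i\backslash X$ and $v_i=\vol(M_i)$. Let $M_i^s$ be the set of points where the injectivity radius exceeds $s$. For any $s$, the preimage of a compact subset of $\G\backslash X$ lies in $M_i^s$ for large $i$. Therefore
\begin{equation}\label{E:sofic}
\vol(M_i^s)/v_i\to1\qquad\text{for every }s.
\end{equation}
This says that the spaces $\G_i\backslash G$ form a sofic approximation to $G$.

Let $\Omega_i$ be the set of finite subsets of $M_i^{4r}$ with pairwise distances at least $2r$. The preimage $\tilde\omega\subset X$ of $\omega\in\Omega_i$ is a packing, and $\G_ig\mapsto g^{-1}\tilde\omega$ is the associated {\bf microstate}. For $\nu\in\Prob(\Omega_i)$, let $\Emp(\nu)\in\Prob_G(\Omega)$ be the law of $g^{-1}\tilde\omega$, where $\omega$ has law $\nu$ and $\G_ig$ is independent and uniform. Its intensity is $v_i^{-1}\int|\omega|\,\dee\nu$.

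Write $\fm=\fm_{M_i}$ and define
$$\Xi_i=\int_{\Omega_i}\lambda^{|\omega|}\,\dee\fm\le e^{\lambda v_i},\qquad
\dee\pi_i=\Xi_i^{-1}\lambda^{|\omega|}1_{\Omega_i}\,\dee\fm.$$
If $H(\nu)=-\int\log(\dee\nu/\dee\fm)\,\dee\nu$ is the entropy of $\nu$, then the relative entropy
$$D(\nu\,|\,\pi_i)=\log\Xi_i-H(\nu)-\log\lambda\int|\omega|\,\dee\nu$$
is the free energy of $\nu$, normalized to have minimum zero.

For $z\in M_i^{5r}$, let $P_z$ be the kernel which resamples the points in $B(z,1)$ according to $\pi_i$, conditionally on the other points. With $\|\cdot\|$ the total variation norm, put
$$\delta_i(\nu)=\frac1{\vol(M_i^{5r})}\int_{M_i^{5r}}\|\nu-\nu P_z\|\,\dee z.$$

\begin{lem}\label{L:emp}
Let $B=B(o,1)$ and let $f$ be local with $|f|\le1$. Then
$$|\Emp(\nu)(f-P_Bf)|\le\delta_i(\nu)+o(1)$$
as $i\to\infty$, uniformly in $\nu\in\Prob(\Omega_i)$.
\end{lem}

\begin{proof}
Suppose $f$ depends only on $B(o,R)$. Let $f_g(\omega)=f(g^{-1}\tilde\omega)$ and $z=\G_igo$. If $z\in M_i^{R+5r}$ then $(P_Bf)(g^{-1}\tilde\omega)=(P_zf_g)(\omega)$. So such a $g$ contributes at most $\|\nu-\nu P_z\|$. By (\ref{E:sofic}), the remaining $g$ have measure $o(1)$.
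\end{proof}

\subsection{Proof of Proposition \ref{P:dense}}

\begin{proof}
Let $\G$ be the lattice preserving $S$. Since $\delta_i(\pi_i)=0$, Lemmas \ref{L:limit} and \ref{L:emp} show that every limit point of $\Emp(\pi_i)$ is an invariant Gibbs measure.

The image of $S$ in $M_i$ has $\tau v_i$ points. For large $i$, the unit balls about them lie in $M_i^{4r}$. Placing at most one point in each of these balls always gives an element of $\Omega_i$. So
$$\Xi_i\ge(1+\lambda b)^{\tau v_i}.$$
Let $\rho_i$ be the intensity of $\Emp(\pi_i)$. By Jensen's inequality,
$$e^{\rho_iv_i}\ge\int_{\Omega_i}\rho_i^{|\omega|}\,\dee\fm
=\Xi_i\int(\rho_i/\lambda)^{|\omega|}\,\dee\pi_i\ge\Xi_i(\rho_i/\lambda)^{\rho_iv_i}.$$
Hence $\rho_i\log(e\lambda/\rho_i)\ge v_i^{-1}\log\Xi_i\ge\tau\log(1+\lambda b)$. Now pass to a limit point.
\end{proof}

\subsection{Proof of Proposition \ref{P:dilute}}

\begin{proof}
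An {\bf update} at $z\in X$ applies the kernel $P_{B(z,1)}$. It can be carried out by drawing independent Poisson samples of intensity $\lambda$ in $B(z,1)$ until one forms a packing with the points outside. Start from the empty packing, and perform updates at the points $(z,t)$ of a unit rate Poisson process on $X\times[0,\infty)$. Each point carries its own sequence of samples.

An update depends directly only on earlier updates centered within distance $2r+2$. The expected number of chains of $k$ such dependencies, starting in a given bounded set before time $t$, is $O((Ct)^k/k!)$. So the configuration in a bounded set at time $t$ is almost surely determined by finitely many updates, and the process is well defined. Let $\mu_t$ be its law at time $t$. This is $G$-invariant. It is also a Bernoulli factor: if $F$ is a fundamental domain for $\Lambda$, let $Z_g$ be the $g^{-1}$-translate of the updates centered in $gF$.

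Take any lattice and chain as above. Run the same process on $M_i$, with centers in $M_i^{5r}$, and let $\nu_{i,t}$ be its law at time $t$. By (\ref{E:sofic}) and the bound on chains, $\Emp(\nu_{i,t})(h)\to\mu_t(h)$ for every bounded measurable local $h$.

\medskip\noindent{\bf Claim}. $\displaystyle\int_0^\infty\delta_i(\nu_{i,t})^2\,\dee t\le\frac{2\lambda v_i}{\vol(M_i^{5r})}$.

\begin{proof}[Proof of Claim]
Let $\nu^{(k)}$ be the law after $k$ updates, so that $\nu^{(k+1)}$ is the average of $\nu^{(k)}P_z$ over $z$. Since $P_z$ is a conditional distribution of $\pi_i$, the chain rule gives
$$D(\nu\,|\,\pi_i)=D(\nu\,|\,\nu P_z)+D(\nu P_z\,|\,\pi_i).$$
Average over $z$, and use convexity of relative entropy and Pinsker's inequality. We obtain
$$D(\nu^{(k)}\,|\,\pi_i)-D(\nu^{(k+1)}\,|\,\pi_i)\ge\tfrac12\delta_i(\nu^{(k)})^2.$$
Since $D(\nu^{(0)}\,|\,\pi_i)=\log\Xi_i\le\lambda v_i$, it follows that $\sum_k\delta_i(\nu^{(k)})^2\le2\lambda v_i$. The measure $\nu_{i,t}$ is a mixture of the $\nu^{(k)}$, and the weight of each one integrates over $t$ to $1/\vol(M_i^{5r})$. The claim follows because $\delta_i^2$ is convex.
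\end{proof}

Let $B=B(o,1)$ and let $f$ be continuous and local with $|f|\le1$. The claim, Lemma \ref{L:emp} and Fatou's Lemma give
$$\int_0^\infty|\mu_t(f-P_Bf)|^2\,\dee t\le2\lambda.$$
So $\bar\mu_T=T^{-1}\int_0^T\mu_t\,\dee t$ satisfies $|\bar\mu_T(f-P_Bf)|\le\sqrt{2\lambda/T}$. By Lemma \ref{L:limit}, every limit point of $\bar\mu_T$ as $T\to\infty$ is Gibbs.
\end{proof}

\section{An entropy inequality for Bernoulli factors}\label{S:ineq}

In this section and the next, constants depend only on $d$ and the fixed lattice $\Lambda$.

\begin{thm}\label{thm:factor}
If $r\ge5$ then every Bernoulli factor has intensity at most $Cre^{-2nr}$.
\end{thm}

\subsection{Opposite caps}

Fix a unit tangent vector $v$ at $o$. Let $A^\pm$ be the set of $x$ such that $r-2<\dist(o,x)<r-1$ and the direction from $o$ to $x$ makes an angle less than $\pi/4$ with $\pm v$. The two caps have the same volume, which is at least $e^{nr}/C$. They are at distance more than $2$ from each other.

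\begin{lem}\label{L:caps}
There is a constant $m$, independent of $r$, such that every measurable $J\ge0$ on $X$ satisfies
$$\sum_{g\in\Lambda}\min\left(\int_{gA^+}J,\ \int_{gA^-}J\right)\le m\int_XJ.$$
\end{lem}

\begin{proof}
Fix a point $\zeta$ at infinity. For each $g$, one of the vectors $\pm gv$ makes an angle at least $\pi/2$ with the direction from $go$ to $\zeta$. Let $A_g$ be the corresponding cap $gA^\pm$. It suffices to bound the number of sets $A_g$ containing a given point $x$.

If $x\in A_g$ then the triangle with vertices $x,go,\zeta$ has angle at least $\pi/4$ at $go$. So the distance from $go$ to the ray $[x,\zeta)$ is at most $\operatorname{arccosh}(1/\sin(\pi/8))<2$. Since $r-2<\dist(x,go)<r-1$, the point $go$ is within distance $6$ of the point of this ray at distance $r$ from $x$. The number of $g\in\Lambda$ with $go$ in a ball of radius $6$ is uniformly bounded.
\end{proof}

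\subsection{Proof of Theorem \ref{thm:factor}}

\begin{proof}
Let $\omega$ be the random packing, $\rho>0$ its intensity, and $Z=(Z_g)_{g\in\Lambda}$ the input. Let $Y_x$ be the indicator that $\omega$ meets $B(x,1)$, so that $\E Y_x=b\rho$. Put
$$S^\pm=\frac1{2b}\int_{A^\pm}Y_x\,\dee x.$$
The ball $B(o,r)$ contains at most one point of $\omega$. Therefore $0\le S^\pm\le1/2$ and $S^+S^-=0$.

Given $Z$, let $\xi^+,\xi^-$ be independent $\{0,1\}$-valued variables with means $S^+,S^-$. Each equals $1$ with probability $p=\rho\vol(A^+)/2$, but they are never both $1$. So their joint law vanishes on a set of product measure $p^2$, and their mutual information satisfies
\begin{equation}\label{E:lower}
I(\xi^+;\xi^-)\ge-\log(1-p^2)\ge\rho^2e^{2nr}/C.
\end{equation}

Order $\Lambda$ by i.i.d.\ uniform labels, independent of everything else. Let $Z_{<g}$ and $Z_{\le g}$ be the restrictions of $Z$ to the corresponding initial segments. Let $I^\pm_g$ be the average, over the order, of $I(\xi^\pm;Z_g\,|\,Z_{<g})$.

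\medskip\noindent{\bf Claim 1}. $I(\xi^+;\xi^-)\le\sum_{g\in\Lambda}\min(I_g^+,I_g^-)$.

\begin{proof}[Proof of Claim 1]
By conditional independence and martingale convergence, $I(\xi^+;\xi^-)$ is the limit of
\begin{equation}\label{E:three}
I(\xi^+;Z_F)+I(\xi^-;Z_F)-I(\xi^+,\xi^-;Z_F)
\end{equation}
as the finite set $F$ increases to $\Lambda$. Fix the order, and expand all three terms by the chain rule along $F$. The information which $Z_g$ provides about the pair is at least what it provides about either member. So (\ref{E:three}) is at most
$$\sum_{g\in F}\min_\pm I(\xi^\pm;Z_g\,|\,Z_{\{h\in F:\,h<g\}}).$$
The inputs are independent, so for $g\notin E$ we have $I(\xi^\pm;Z_g\,|\,Z_E)=I(\xi^\pm,Z_E;Z_g)$. This increases with $E$. We may therefore condition on all of $Z_{<g}$ in the last sum. Now average over the order.
\end{proof}

Let $\Psi(s,t)=s\log(s/t)-s+t$, and define
$$J_g(x)=\E\,\Psi\big(\E[Y_x\,|\,Z_{\le g}],\ \E[Y_x\,|\,Z_{<g}]\big),$$
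where the outer expectation includes the order.

\medskip\noindent{\bf Claim 2}. $I_g^\pm\le b^{-1}\int_{A^\pm}J_g$, and $\sum_gJ_g(x)\le b\rho\log(1/b\rho)$ for every $x$.

\begin{proof}[Proof of Claim 2]
Let $s=\E[S^\pm\,|\,Z_{\le g}]$ and $t=\E[S^\pm\,|\,Z_{<g}]$. Then $I_g^\pm$ is the expectation of $\Psi(s,t)+\Psi(1-s,1-t)$. Since $s,t\le1/2$,
$$\Psi(1-s,1-t)=\int_t^s\frac{s-y}{1-y}\,\dee y\le\int_t^s\frac{s-y}{y}\,\dee y=\Psi(s,t).$$
The function $\Psi$ is jointly convex and homogeneous of degree one. So $\E\Psi(s,t)\le(2b)^{-1}\int_{A^\pm}J_g$. This proves the first inequality.

Let $\varphi(y)=y\log y$. For a fixed order, the expectation defining $J_g(x)$ equals
$$\E\varphi(\E[Y_x\,|\,Z_{\le g}])-\E\varphi(\E[Y_x\,|\,Z_{<g}]).$$
As $g$ varies, these are increments over disjoint intervals of a quantity which increases with the conditioning. So their sum is at most $\E\varphi(Y_x)-\varphi(\E Y_x)=-\varphi(b\rho)$.
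\end{proof}

Let $J$ be the function $J_g$ for $g$ the identity. Equivariance gives $J_g(x)=J(g^{-1}x)$. Integrating the second part of Claim 2 over a fundamental domain yields
$$\int_XJ\le\vol(\Lambda\backslash X)\,b\rho\log(1/b\rho).$$
By Claims 1 and 2 and Lemma \ref{L:caps},
$$I(\xi^+;\xi^-)\le\frac1b\sum_{g}\min_\pm\int_{g^{-1}A^\pm}J\le C\rho\log(1/b\rho).$$
Comparing with (\ref{E:lower}) gives $\rho\le Ce^{-2nr}\log(1/b\rho)$. Either $\rho\le e^{-2nr}$, or the logarithm is at most $Cr$. The theorem follows in both cases.
\end{proof}

\section{Coexistence of invariant phases}\label{S:coexist}

It remains to find a periodic packing which is much denser than any Bernoulli factor.

\begin{lem}\label{L:arith}
For every $r\ge1$ there is a lattice orbit in $X$ whose points are pairwise at distance at least $2r+2$, and which has at least $e^{-dr}/C$ points per unit volume.
\end{lem}

\begin{proof}
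Let $Q(x)=x_1^2+\dots+x_d^2-x_0^2$. Identify $X$ with $\{Q=-1,\ x_0>0\}$ and take $o=(1,0,\dots,0)$. The group $G_\Z$ of integer matrices in $G$ is a lattice \cite{BHC62}. Choose a prime $p$ with $e^{r+1}\le p\le3e^{r+1}$. Let $\G<G_\Z$ be the stabilizer of $o$ modulo $p$. Its index is at most the number of solutions of $Q=-1$ modulo $p$, which is at most $2p^d$. The stabilizer of $o$ in $G_\Z$ is a fixed finite group. So $\G o$ has at least $p^{-d}/C$ points per unit volume.

If $x,y\in\G o$ are distinct then $x-y\in p\Z^{d+1}$. Hence the positive integer
$$Q(x-y)=2\cosh\dist(x,y)-2$$
is divisible by $p^2$. Therefore $e^{\dist(x,y)}\ge p^2\ge e^{2r+2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coexist}]
Let $\mu_-$ be given by Proposition \ref{P:dilute}. Intensity is continuous and affine, so Theorem \ref{thm:factor} gives the bound on $\rho(\mu_-)$.

Let $\mu_+$ be given by Proposition \ref{P:dense} and Lemma \ref{L:arith}. Its intensity $\rho$ satisfies
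\begin{equation}\label{E:plus}
\rho\log(e\lambda/\rho)\ge C^{-1}e^{-dr}\min(\lambda,1)(1+\log^+\lambda).
\end{equation}
For $0<\eps<1$ let $\rho_0=\eps r^{-1}e^{-dr}\min(\lambda,1)$. Then
$$\rho_0\log(e\lambda/\rho_0)\le C\eps\big(1+\log(1/\eps)\big)e^{-dr}\min(\lambda,1)(1+\log^+\lambda).$$
If $\eps$ is a small enough constant, this is less than the right side of (\ref{E:plus}). The function $y\log(e\lambda/y)$ increases on $[0,\lambda]$, and $\rho_0\le\lambda$. So $\rho\ge\rho_0$.

Finally, since $d\ge3$, we can choose $r_0\ge5$ so that $C^2r^2e^{-(d-2)r}<1$ for $r\ge r_0$. The last statement follows by comparing the two bounds.
\end{proof}

\section{The uniqueness threshold}\label{S:threshold}

This section proves Theorem \ref{thm:threshold}. We allow the activity to vary in space. For a bounded measurable $a\ge0$ with bounded support, let $\nu_a$ be the law on packings with density $\Xi(a)^{-1}\prod_{x\in\omega}a(x)$ with respect to $\fm_{\{a>0\}}$. Let $q_a(x)$ be the $\nu_a$-probability that $B(x,2r)$ is empty. Then $\nu_a$ has intensity function $aq_a$.

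Given a Borel set $A$, let $a_t$ equal $ta$ on $A$ and $a$ elsewhere. Differentiating $\log\Xi(a_t)$ gives
\begin{equation}\label{E:void}
-\log\nu_a\{\omega\cap A=\emptyset\}=\log\frac{\Xi(a_1)}{\Xi(a_0)}=\int_0^1\int_Aa(y)\,q_{a_t}(y)\,\dee y\,\dee t.
\end{equation}

For completeness we recall the uniqueness argument of Michelen and Perkins.

\begin{lem}[\cite{MP21}]\label{L:unique}
If $\lambda V<e$ then there is at most one Gibbs measure.
\end{lem}

\begin{proof}
Let $\Delta_k$ be the supremum of $|q_a(x)^{1/2}-q_{a'}(x)^{1/2}|$ over $x$ and over $a,a'\le\lambda$ which agree on $B(x,2rk)$. By (\ref{E:void}) with $A=B(x,2r)$, we have $q_a(x)^{1/2}=e^{-w/2}$, where $w=\iint a\psi^2$ and $\psi(t,y)=q_{a_t}(y)^{1/2}$. Interpolate linearly between the functions $\psi$ for $a$ and $a'$. Cauchy--Schwarz gives
$$\Delta_k\le\sup_{w\ge0}e^{-w/2}\sqrt{w\lambda V}\,\Delta_{k-1}=\sqrt{\lambda V/e}\,\Delta_{k-1}.$$
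So $\Delta_k\to0$. Inside $B(o,R)$, a Gibbs measure is a mixture of laws $\nu_a$ with $a\le\lambda$ everywhere and $a=\lambda$ on $B(o,R-2r)$. Letting $R\to\infty$ in (\ref{E:void}), all Gibbs measures give each bounded set the same probability of being empty. These probabilities determine the measure.
\end{proof}

For the other direction, fix $c>e$ and a sequence $(d_j,r_j)$ with $r_j\sqrt{d_j}\to\infty$. It suffices to find non-invariant Gibbs measures at activity $c/V$ along a subsequence. We may assume that $d_j$ is constant or tends to infinity, and we usually omit $j$. From now on $o(1)$ refers to $j\to\infty$, and constants do not depend on $j$.

\subsection{The mean field equation}

Put
$$\sigma=\frac{\tanh2r}{\sqrt n},\qquad \ell=\frac{\log\cosh2r}{\sigma}\ge r\sqrt n.$$
Thus $\ell\to\infty$. In the upper half-space model let $h=-\log(\text{height})$, which is a Busemann function. Let $y$ be uniform in $B(x,2r)$. Slicing the ball horizontally shows that $h(y)-h(x)$ has density proportional to $[e^t(\cosh2r-\cosh t)]_+^{n/2}$, which is log-concave. Write $h(y)-h(x)=\sigma(\ell+s)$. Then $s$ has a density $K_j$ proportional to
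$$\left[1-\left(\frac{e^{\sigma s}-1}{\tanh2r}\right)^2\right]_+^{n/2}.$$
These log-concave functions have maximum $1$ at $s=0$. They converge pointwise to $e^{-s^2/2}$ if $d_j\to\infty$, and to $[e^{s/\sqrt n}(2-e^{s/\sqrt n})]_+^{n/2}$ if $d_j$ is constant. By log-concavity, they are all bounded by $Ce^{-|s|/C}$.

So $K_j$ converges in $L^1$ to a log-concave probability density $K$ with exponential tails. In both cases $K$ is absolutely continuous on $\R$, smooth where it is positive, and $K'\in L^1$. We write
$$(K\star u)(t)=\int K(s)u(t+s)\,\dee s.$$

\begin{lem}\label{L:mf}
Fix $C_0$. Uniformly over $x\in X$ and $a\le C_0/V$ with bounded support,
$$-\log q_a(x)=\int_{B(x,2r)}a\,q_a+o(1).$$
\end{lem}

\begin{proof}
Let $(\mathbf Af)(y)=\int_{B(y,2r)}f$. For a small constant $\eps>0$, the positive function $e^{-\eps h/\sigma}$ is an eigenfunction of $\mathbf A$ with eigenvalue $V\int K_j(s)e^{-\eps(\ell+s)}\,\dee s=o(V)$. By the Schur test, $\mathbf A$ has norm $o(V)$ on $L^2(X)$.

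Let $B=B(x,2r)$ and let $W$ be a ball containing the support of $a$. For $y\in W$, let $\Delta(y)$ be the supremum of $|q_{a'}(y)-q_{a''}(y)|$ over all $a',a''\le C_0/V$ which are supported in $W$ and agree outside $B$. Put $\Delta=0$ outside $W$. On $W$ this is a supremum of continuous functions, so $\Delta\in L^2(X)$.

Apply (\ref{E:void}) with $A=B(y,2r)$ to $a'$ and $a''$. The functions $a'_t,a''_t$ again agree outside $B$. Hence
$$\Delta\le(C_0/V)\,\mathbf A(\Delta+1_B).$$
So $\|\Delta\|_2\le o(1)(\|\Delta\|_2+\sqrt V)$, which gives $\|\Delta\|_2=o(\sqrt V)$. Now apply (\ref{E:void}) with $A=B$. Replacing $q_{a_t}$ by $q_a$ changes the right side by at most $(C_0/V)\int_B\Delta=o(1)$.
\end{proof}

Suppose $a(y)=V^{-1}\mathfrak a(\dist(o,y)/\sigma)$ is radial, with $\mathfrak a\le C_0$. Then the intensity of $\nu_a$ is also radial, and we write it as $V^{-1}u(\dist(o,y)/\sigma)$. Note that $0\le u\le\mathfrak a$.

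For fixed $j$, large spheres about $o$ converge to horospheres. So as $\dist(o,y)\to\infty$, the law of $\dist(o,\cdot)-\dist(o,y)$ on $B(y,2r)$ converges in total variation to the law of $\sigma(\ell+s)$. By Lemma \ref{L:mf} there are numbers $x_*=x_*(j)\ge\ell$ such that
\begin{equation}\label{E:delay}
u(x)=\mathfrak a(x)\exp\big(-(K\star u)(x+\ell)\big)+o(1)\qquad\text{for }x\ge x_*,
\end{equation}
uniformly in $x$ and $\mathfrak a$.

\subsection{Stability of fronts}

Let $F(y)=ce^{-y}$ and $Tu=F(K\star u)$. Since $c>e$, the fixed point $u_*$ of $F$ exceeds $1$. It is repelling, because $F'(u_*)=-u_*$. Let $0<\alpha<u_*<\beta$ be the fixed points of $F\circ F$ nearest to $u_*$. Then $F$ exchanges $\alpha$ and $\beta$, so $\log\beta-\log\alpha=\beta-\alpha$. The geometric mean is less than the logarithmic mean, so
\begin{equation}\label{E:ab}
\alpha\beta<1.
\end{equation}

Koenigs' linearization at $u_*$ extends by iteration to an increasing diffeomorphism $\Phi:\R\to(\alpha,\beta)$ with $\Phi(0)=u_*$ and
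$$F(\Phi(t))=\Phi(-u_*t).$$
Differentiating gives $u_*\Phi'(-u_*t)=F(\Phi(t))\Phi'(t)$. Applying this twice shows that $\Phi'(u_*^2t)/\Phi'(t)\to\alpha\beta/u_*^2<1$ as $|t|\to\infty$. So $\Phi'$ is bounded. The function $\psi=\Phi''/\Phi'$ satisfies $u_*\psi(-u_*t)=\Phi'(t)-\psi(t)$, so it is bounded too. Thus
\begin{equation}\label{E:phi}
e^{-C|s|}\le\Phi'(t+s)/\Phi'(t)\le e^{C|s|}\qquad\text{for all }s,t.
\end{equation}

\begin{defn}
Let $\kappa>0$ be a small constant, chosen below. A {\bf front} is a function $U=\Phi\circ y$, where $y:\R\to\R$ is $C^1$ and $|y'|\ge\kappa$ everywhere. Its {\bf center} is the zero of $y$. A function $u$ is {\bf $\eta$-close} to $U$ on a set if $|u-U|\le\eta\sqrt U$ there.
\end{defn}

A front tends to $\alpha$ on one side of its center and to $\beta$ on the other, uniformly over all fronts.

\begin{lem}\label{L:front}
There are $\kappa>0$, $\theta<1$ and $C$ such that the following holds for all small $\eta>0$. If a measurable function $u$ is $\eta$-close on $\R$ to a front $U$, then $Tu$ is $\theta\eta$-close on $\R$ to a front $U_1$. Moreover $U_1(\pm\infty)=U(\mp\infty)$, and the two centers are within distance $C$.
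\end{lem}

\begin{proof}
The first step compares $U$ with a shallower profile which it crosses only once, a device that goes back to \cite{KPP37}.

\medskip\noindent{\bf Claim 1}. If $\kappa$ is small then there is $\kappa'>\kappa$ such that $|(\Phi^{-1}\circ TU)'|\ge\kappa'$ for every front $U$.

\begin{proof}[Proof of Claim 1]
Suppose $U=\Phi\circ y$ with $y'\ge\kappa$; the other case is the same with signs reversed. Write $K\star U=\Phi\circ y_1$. Fix $t$, and choose $p\in\R$ with
$$\int K(s)\Phi(p+\kappa s)\,\dee s=(K\star U)(t).$$
By (\ref{E:phi}) and the exponential tails of $K$, we have $y_1(t)=p+O(\kappa)$.

The function $f(s)=U(t+s)-\Phi(p+\kappa s)$ has the same sign as the non-decreasing function $y(t+s)-p-\kappa s$. Also $\int Kf=0$. So there is $s_0$ with $K(s_0)>0$ such that $(s-s_0)f(s)\ge0$ for all $s$. Since $K'/K$ is non-increasing,
$$-\int K'f=\int\left(\frac{K'(s_0)}{K(s_0)}-\frac{K'}{K}\right)Kf\ge0.$$
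Therefore
$$(K\star U)'(t)=-\int K'(s)U(t+s)\,\dee s\ge\kappa\int K(s)\Phi'(p+\kappa s)\,\dee s.$$
By (\ref{E:phi}), this gives $y_1'(t)\ge\kappa(1-C\kappa)$. Since $TU=\Phi(-u_*y_1)$ and $u_*>1$, the claim follows.
\end{proof}

So $TU$ is a front whose limits are those of $U$, exchanged. Its center is a bounded distance from that of $U$, because fronts approach their limits uniformly. Let
$$w=Tu-TU=TU\cdot\big(e^{-K\star(u-U)}-1\big).$$
Since $K'\in L^1$, the function $w$ is $C^1$ and $|w|+|w'|\le C\eta$. By (\ref{E:ab}) we can fix $\sqrt{\alpha\beta}<\theta_0<\theta<1$.

\medskip\noindent{\bf Claim 2}. There is $\delta>0$ such that, for small $\eta$, we have $|w|\le\theta_0\eta\sqrt{TU}$ wherever $TU$ is within $2\delta$ of $\{\alpha,\beta\}$.

\begin{proof}[Proof of Claim 2]
Let $\{z,z'\}=\{\alpha,\beta\}$ and suppose $|TU(t)-z|\le2\delta$. Because $U-z'$ has constant sign,
$$(K\star|U-z'|)(t)=|(K\star U)(t)-z'|=O(\delta).$$
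So $(K\star\sqrt U)(t)=\sqrt{z'}+O(\delta)$. This implies $|w(t)|\le\eta\big(z\sqrt{z'}+O(\delta+\eta)\big)$. Finally, $z\sqrt{z'}=\sqrt{\alpha\beta}\sqrt z$.
\end{proof}

Let $\chi:[\alpha,\beta]\to[0,1]$ be smooth, equal to $0$ within $\delta$ of the endpoints and equal to $1$ at distance at least $2\delta$ from them. Put
$$U_1=TU+\chi(TU)\,w.$$
This differs from $TU$ by $O(\eta)$ in $C^1$, and only where $TU\in[\alpha+\delta,\beta-\delta]$. By Claim 1, $U_1$ is a front when $\eta$ is small, and its center is near that of $TU$. By Claim 2,
$$|Tu-U_1|=(1-\chi(TU))|w|\le\theta\eta\sqrt{U_1}.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{thm:threshold}}

\begin{proof}
Fix $\eta$ as in Lemma \ref{L:front} with $\eta\sqrt\beta<(\beta-\alpha)/4$, and fix $\theta'\in(\theta,1)$. Let $R\ge x_*+2\ell$. Define $\bar u(x)=\Phi(\kappa(x-R))$ for $x\le R+0.5\ell$, and $\bar u(x)=0$ for larger $x$. Choose the radial activity
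$$\mathfrak a(x)=\begin{cases}c,&x<R-0.6\ell,\\
\bar u(x)\exp\big((K\star\bar u)(x+\ell)\big),&x\ge R-0.6\ell.\end{cases}$$
It is bounded by $\max(c,\beta e^\beta)$. Let $\nu^R$ be the corresponding law and $u$ its intensity profile, which satisfies (\ref{E:delay}). All errors below are uniform in $R$.

Call $x_0\le R$ {\bf good} if there is a front $U$ with center $x_0$ such that $u$ is
\begin{itemize}
\item $\eta$-close to $U$ on $[x_0,x_0+0.3\ell]$, and
\item $\theta'\eta$-close to $U$ on $[x_0-0.9\ell,x_0]$.
\end{itemize}

\noindent{\bf Claim 1}. For large $j$, the point $R$ is good.

\begin{proof}[Proof of Claim 1]
The function $\bar u$ satisfies (\ref{E:delay}) for $x\ge R-0.9\ell$. For $x\ge R-0.6\ell$ this is the definition of $\mathfrak a$. On the remaining interval, $\bar u(x)=\alpha+o(1)$ and $(K\star\bar u)(x+\ell)=\beta+o(1)$, while $F(\beta)=\alpha$.

Up to $o(1)$, the right side of (\ref{E:delay}) depends only on values beyond $x+\ell/2$. Both $u$ and $\bar u$ vanish beyond $R+0.5\ell$. Moving inward in three steps of length at most $\ell/2$, we obtain $u=\bar u+o(1)$ on $[R-0.9\ell,\infty)$.
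\end{proof}

\noindent{\bf Claim 2}. For large $j$, if $x_0\ge x_*+2\ell$ is good then some $x_1=x_0-\ell+O(1)$ is good.

\begin{proof}[Proof of Claim 2]
Suppose $u$ is $\eta$-close to a front $U$ on an interval $I$. Apply Lemma \ref{L:front} to the function which equals $u$ on $I$ and $U$ elsewhere, and shift the resulting front by $-\ell$. By (\ref{E:delay}), $u$ is $(\theta\eta+o(1))$-close to this new front at every $x\in[x_*,R-0.6\ell)$ such that $x+\ell$ is at distance at least $\ell/20$ from the complement of $I$. We use this observation twice.

First take the front $U$ at $x_0$ and $I=[x_0-0.9\ell,x_0+0.3\ell]$. We obtain a front $U_1$ with center $x_1=x_0-\ell+O(1)$, and $u$ is $\theta'\eta$-close to $U_1$ on $[x_1-0.8\ell,x_1+0.2\ell]$.

On $[x_1+0.2\ell,x_1+0.3\ell]$, both $U$ and $U_1$ are within $o(1)$ of $U(-\infty)=U_1(+\infty)$. There $u$ is $\theta'\eta$-close to $U$, and hence $\eta$-close to $U_1$.

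Now take the front $U_1$ and $I=[x_1-0.8\ell,x_1+0.3\ell]$. We obtain a front $U_2$ with center $x_1-\ell+O(1)$, and $u$ is $(\theta\eta+o(1))$-close to $U_2$ on $[x_1-0.9\ell,x_1-0.8\ell]$. On this interval both $U_1$ and $U_2$ are within $o(1)$ of $U_1(-\infty)=U_2(+\infty)$. So $u$ is $\theta'\eta$-close to $U_1$ there. Thus $x_1$ is good.
\end{proof}

Fix a large $j$. By Claims 1 and 2, for every $R$ there is a good point $x_0\in[x_*,x_*+2\ell]$. Consider the intervals $[x_0-0.2\ell,x_0-0.1\ell]$ and $[x_0+0.1\ell,x_0+0.2\ell]$. The profile $u$ is within $(\beta-\alpha)/3$ of $\alpha$ on one of them, and within $(\beta-\alpha)/3$ of $\beta$ on the other.

Let $R\to\infty$ along a subsequence for which $x_0$ converges and $\nu^R\to\mu$. Every unit ball $B$ eventually lies in the region of activity $\lambda=c/V$, and then $\nu^RP_B=\nu^R$. The intensity measure of $\mu$ is at most $\lambda\vol$. So $\mu$ is Gibbs by Lemma \ref{L:limit}. It has different average intensities on two spherical shells, so it is not $G$-invariant.

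Translates of a Gibbs measure are Gibbs, so uniqueness fails at $c/V$. Together with Lemma \ref{L:unique}, this gives $\lambda_u(d,r)V\to e$.
\end{proof}

\section{Open Questions}\label{S:oq}

\begin{enumerate}
\item Is there a phase transition in $\HH^3$ for arbitrarily small radii? After rescaling, this is the limit in which the curvature tends to zero.

\item For fixed $d\ge3$ and large $r$, does uniqueness fail at every activity between those of Theorem \ref{thm:threshold} and those of Theorem \ref{thm:coexist}?

\item At what activity does a second invariant Gibbs measure first appear? Periodic packings denser than those of Lemma \ref{L:arith} would lower the bound in Theorem \ref{thm:coexist}.

\item For $d\ge3$, does the pressure $\limsup_iv_i^{-1}\log\Xi_i$ depend on the choice of lattice and chain?
\end{enumerate}

\appendix
\section{Notation index}\label{S:ni}

\begin{itemize}
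\item $X=\HH^d$ has base point $o$ and orientation-preserving isometry group $G$, and $n=d-1$;
\item $r$ is the radius, $\lambda$ the activity, $V=\vol B(o,2r)$ and $b=\vol B(o,1)$;
\item $\Omega$ is the space of packings, $P_A$ the Gibbs kernel and $\rho$ the intensity;
\item $\Lambda$ is the cocompact lattice used to define Bernoulli factors;
\item $M_i=\G_i\backslash X$ has volume $v_i$, model space $\Omega_i$, partition function $\Xi_i$ and Gibbs law $\pi_i$;
\item $K$ and $\ell$ are the kernel and the delay in (\ref{E:delay}).
\end{itemize}

\end{document}
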